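\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\boldsymbol{\omega}}

\begin{document}

\title[Binary prime problems with fractional powers]{Binary prime problems with fractional powers outside a set of dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11P32, 11N05, 11K55, 42B20}

\begin{abstract}
We show that $p+[p^c]$ is prime for infinitely many primes $p$, for all $c\in(0,1)$ outside a set of Hausdorff dimension zero. We prove corresponding results for Goldbach's problem with fractional powers.
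\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Binary problems with fractional powers}

Throughout, $p$ and $q$ denote primes and $[x]$ is the integer part of $x$. Additive problems with non-integral powers of primes go back to Piatetski-Shapiro \cite{PS}. Tolev \cite{Tol} showed that, for $1<c<15/14$, every large real number is close to a sum of three $c$-th powers of primes. With two primes one meets the same obstacles as in the Goldbach and twin prime problems. The standard example is the equation
\begin{equation}\label{goldbach}
[m_1^c]+[m_2^c]=N.
\end{equation}
It is soluble in integers for all large $N$ if $1<c<3/2$, by work of Deshouillers \cite{Des} and Konyagin \cite{Kon}. Kumchev \cite{Kum} showed that $m_1$ can be taken prime if $1<c<16/15$. With both variables prime, Laporta \cite{Lap} solved \eqref{goldbach} for almost all $N$ when $1<c<17/16$, and Baker \cite{Bak} saved a power in the number of exceptional $N$ when $1<c<24/19$. For all large $N$, the sieve gives the following.

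\begin{theorem}[Petrov--Tolev \cite{PT}]
Let $1<c<29/28$. For every large $N$, equation \eqref{goldbach} has a solution in which $m_1$ is prime and $m_2$ has at most $[52/(29-28c)]+1$ prime factors.
\end{theorem}

Petrov and Tolev conjecture that two prime factors suffice when $c$ is close to $1$. The matching problem of twin prime type asks whether $p$ and $p+[p^c]$ are both prime infinitely often, where $0<c<1$. We know of no explicit $c$ for which this has been proved.

\subsection*{Exceptional sets of parameters}

Several binary problems have been solved for Lebesgue almost all values of a parameter. Balog \cite{Bal} showed that $[p^c]$ is prime infinitely often for almost all $c>1$. Harman \cite{Har} and Li and Pan \cite{LP} treated primes close to $\alpha p$ for almost all $\alpha>0$. In such results the parameter serves as a third variable of full length. To bound the Hausdorff dimension of the exceptional set by $s$, one has to manage with an arbitrary collection of about $X^s$ parameters when the primes have size $X$.

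In this paper we do so for every $s>0$. Let $\pi_c(X)$ be the number of primes $p\le X$ for which $p+[p^c]$ is prime.

\begin{theorem}\label{twin}
For all $c\in(0,1)$ outside a set of Hausdorff dimension zero,
\begin{equation}\label{limsup}
\limsup_{X\to\infty}\frac{\pi_c(X)}{X(\log X)^{-2}}\ge 1 .
\end{equation}
If in addition $c>2/15$, then $\pi_c(X)\sim X(\log X)^{-2}$.
\end{theorem}

For problems of Goldbach type, one exceptional set must serve for every right-hand side.

\begin{theorem}\label{shell}
For every $s>0$ there are $\eta>0$ and a set $E_s\subset(0,\infty)$ of Hausdorff dimension at most $s$ with the following property. If $c\in(0,\infty)\setminus E_s$ and $0<A<B$, then
\begin{equation}\label{asymp}
\sum_{\substack{R<(p^c+q^c)^{1/c}\le R+\Delta\\ A\le p/q\le B}}\log p\,\log q\sim R\Delta\int_A^B(1+u^c)^{-2/c}\,du
\end{equation}
as $R\to\infty$, uniformly for $R^{-\eta}\le\Delta\le1$. In particular, for all $c>0$ outside a set of Hausdorff dimension zero, every large integer has the form $[(p^c+q^c)^{1/c}]$.
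\end{theorem}

\begin{theorem}\label{floor}
For every $s>0$ there is $c_0>1$ such that, for all $c\in(1,c_0)$ outside a set of Hausdorff dimension at most $s$, every large integer has the form $[p^c]+[q^c]$.
\end{theorem}

All three results come from a smoothing inequality, Theorem \ref{smooth}. Its closest relatives are the inequalities of Bourgain \cite{Bou2}, Christ \cite{Chr} and Christ and Zhou \cite{CZ}, in which the averaging is with respect to Lebesgue measure. To reach measures of small dimension we raise an averaging operator to a high power, as in the work of Bourgain and Gamburd \cite{BG} on spectral gaps. This produces long compositions of our curves. The Ax--Schanuel theorem shows that many of these are distinct, and decoupling shows that few of them can correlate with an oscillating function.

We state the smoothing inequality in \S2, deduce the theorems from it in \S\S3--4, and prove it in \S5. The limits of the method are described in \S6.

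\section{A metrical smoothing theorem}

Let $0<s\le1$. An \emph{$s$-measure} is a Borel measure $\mu$ with compact support in $(0,\infty)$ such that $\mu(I)\le|I|^s$ for every interval $I$. By Frostman's lemma \cite[Theorem 8.8]{Mat}, a Borel subset of $(0,\infty)$ which is null for every $s$-measure has dimension at most $s$. Our exceptional sets are Borel, since they are defined by countably many limits of Borel functions.

Let $\chi$ be a real smooth function of compact support, and let $c>0$, $t\in\R$ and $0<\sigma\le1$. For bounded Borel functions $f,g$ put
\begin{align*}
T_{c,t,\sigma}(f,g)&=\int\chi(x)f(x)\,g\big(x+\log(1+\sigma e^{t+(c-1)x})\big)\,dx,\\
G_{c,t}(f,g)&=\int\chi(\tau)f(x)g(y)\,d\tau .
\end{align*}
In the second integral, $(x,y)$ is the point determined by
$$
e^{cx}+e^{cy}=e^{ct},\qquad x-y=\tau .
$$
Let $\mathcal H(\delta)$ be the class of real Borel functions $g$ such that $|g|\le1$ and $|\int_Ig|\le\delta$ for every bounded interval $I$.

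\begin{theorem}\label{smooth}
For each $s\in(0,1]$ there is $\kappa=\kappa(s)>0$ with the following property. Let $\mu$ be an $s$-measure supported in a compact interval $J\subset(0,\infty)$. Let $\lambda\ge1$, and let $f,g$ be real Borel functions bounded by $1$.

(i) If $f$ or $g$ lies in $\mathcal H(\sigma/\lambda)$, then
$$
\int\sup_{|t|\le2}|T_{c,t,\sigma}(f,g)|\,d\mu(c)\ll\lambda^{-\kappa}+\sigma^{\kappa}.
$$

(ii) If $f$ or $g$ lies in $\mathcal H(1/\lambda)$, then
$$
\int\sup_{|t|\le2}|G_{c,t}(f,g)|\,d\mu(c)\ll\lambda^{-\kappa}.
$$
The implied constants depend only on $s$, $J$ and $\chi$.
\end{theorem}

We apply this with $\chi$ in a fixed countable family $\mathcal X$ of non-negative functions. We choose $\mathcal X$ so that, whenever a compact interval lies inside an open one, some member of $\mathcal X$ lies between their indicator functions.

Let $X=2^\nu$, where $\nu$ is a large integer. For an interval $I\subset[0,2]$ put
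$$
P_I(u)=\frac1{|I|}\sum_{u-p\in I}\log p,\qquad f_I(x)=P_I(Xe^x).
$$
For an integer $m\ge0$ put
$$
\Phi_m(x)=2^m\sum_{\log(p/X)\in I_m(x)}\frac{\log p}{p},
$$
where $I_m(x)$ is the dyadic interval of length $2^{-m}$ containing $x$. We set $f_I$ and $\Phi_m$ equal to zero outside $[-L,L)$. Here $L$ is an integer, so large in terms of $J$ and $\chi$ that the truncation does not affect $T$ or $G$ for $c\in J$ and $|t|\le2$. Implied constants may depend on $L$.

\begin{lemma}\label{primes}
Let $\varepsilon>0$ be fixed and $0\le m\le\nu$.

(a) We have $f_I,\Phi_m\ll\nu/|I|$, and $f_I-\Phi_m$ is $O(\nu/|I|)$ times a member of $\mathcal H(2^{-m})$.

(b) If $m\le(1-\varepsilon)\nu$, then $\Phi_m\ll_\varepsilon1$.

(c) If $m=[\nu/4]$, then $\Phi_m\to1$ uniformly on $[-L,L)$ as $\nu\to\infty$.

(d) We have $\Phi_m\to1$ in $L^2[-L,L)$ as $\nu\to\infty$, uniformly for $m\le(13/15-\varepsilon)\nu$.
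\end{lemma}

\begin{proof}
The pointwise bounds in (a) are trivial. Over any interval $I'\subset[-L,L)$, the integrals of $f_I$ and $\Phi_m$ both equal
$$
\sum_{\log(p/X)\in I'}\frac{\log p}p+O(2^{-m}\nu),
$$
which gives the rest of (a). Part (b) is the Brun--Titchmarsh inequality. Part (c) is the prime number theorem for intervals of length $\asymp X^{3/4}$; see \cite{Hux}.

For (d), let $y=X^{2/15+\varepsilon/2}$. Guth and Maynard \cite{GM} proved that $\sum_{u<p\le u+y}\log p\sim y$ for all $u\asymp X$ outside a set of measure $o(X)$. This sum is always $O(y)$. Averaging it over the intervals which define $\Phi_m$, whose lengths are $\gg yX^{\varepsilon/2}$, we get convergence in $L^1$. By (b), this implies convergence in $L^2$.
\end{proof}

\section{Proof of Theorem \ref{twin}}

Let $s\in(0,1]$, and let $\mu$ be an $s$-measure supported in a compact interval $J\subset(0,1)$. It is enough to prove the assertions for $\mu$-almost all $c$. For the second assertion we may assume that $J\subset(2/15,1)$.

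\subsection{Reduction to averages over short intervals}
For $c\in J$ put
$$
j=j(c)=\lceil(1-c)\nu\rceil,\qquad b=\lceil6\kappa^{-1}\log_2\nu\rceil,\qquad \phi_c(x)=x+\log(1+X^{c-1}e^{(c-1)x}).
$$
There is $\varepsilon>0$ such that $\varepsilon\nu\le j-b<j+b\le(1-\varepsilon)\nu$ for all $c\in J$ and all large $\nu$. Write
$$
B_c(f,g)=\int\chi(x)f(x)g(\phi_c(x))\,dx .
$$
Then $B_c=T_{c,t,\sigma}$ with $\sigma=2^{-j}$ and some $t\in[0,1]$.

Fix intervals $I,I'\subset[0,2]$. We have
$$
B_c(f_I,f_{I'})-B_c(\Phi_{j+b},\Phi_{j+b})=B_c(f_I-\Phi_{j+b},f_{I'})+B_c(\Phi_{j+b},f_{I'}-\Phi_{j+b}).
$$
For each of the $O(\nu)$ values of $j$, apply Lemma \ref{primes}(a) and Theorem \ref{smooth}(i) with $\lambda=2^b$. This gives
$$
\int\big|B_c(f_I,f_{I'})-B_c(\Phi_{j+b},\Phi_{j+b})\big|\,d\mu(c)\ll\nu^3\big(2^{-\kappa b}+2^{-\kappa\varepsilon\nu}\big)\ll\nu^{-3}.
$$
The bound is summable over $\nu$. Hence, for $\mu$-almost all $c$,
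\begin{equation}\label{replace}
B_c(f_I,f_{I'})=B_c(\Phi_{j+b},\Phi_{j+b})+o(1)\qquad(\nu\to\infty).
\end{equation}
If $J\subset(2/15,1)$, then Lemma \ref{primes}(d) now yields
\begin{equation}\label{twinlim}
B_c(f_I,f_{I'})=\int\chi+o(1).
\end{equation}

\subsection{A lower bound for all exponents}
For general $J$ we use Bourgain's method of pigeonholing over scales \cite{Bou1}. Let $e_j=\|\Phi_{j+b}-\Phi_{j-b}\|_2^2$. The differences $\Phi_m-\Phi_{m-1}$ are pairwise orthogonal. By Lemma \ref{primes}(b), the sum of $e_j$ over the values of $j$ that occur is therefore $O(b)$. Each value of $j$ corresponds to an interval of exponents of length at most $1/\nu$, so
$$
\int e_{j(c)}\,d\mu(c)\ll b\,\nu^{-s}.
$$
Consequently, for $\mu$-almost all $c$, we have $e_{j(c)}\to0$ as $\nu$ runs through the powers of $2$.

On the support of $\chi$ we have $\phi_c(x)-x\ll2^{-j}$ and $\phi_c'(x)\asymp1$. Thus $x$ and $\phi_c(x)$ lie in the same dyadic interval of length $2^{b-j}$, except for $x$ in a set of measure $O(2^{-b})$. Using Lemma \ref{primes}(b) again, we obtain
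$$
B_c(\Phi_{j+b},\Phi_{j+b})=B_c(\Phi_{j-b},\Phi_{j-b})+O(e_j^{1/2})=\int\chi\,\Phi_{j-b}^2+O(e_j^{1/2}+2^{-b}).
$$
Now $\Phi_{j-b}^2\ge2\Phi_{j-b}-1$, and $\int\chi\Phi_{j-b}\to\int\chi$ by the prime number theorem. With \eqref{replace}, this shows that for $\mu$-almost all $c$,
\begin{equation}\label{twinlow}
B_c(f_I,f_{I'})\ge\int\chi+o(1)\qquad(\nu=2^l,\ l\to\infty).
\end{equation}

\subsection{Completion of the proof}
We may assume that \eqref{twinlow}, and \eqref{twinlim} where it applies, hold for all $\chi\in\mathcal X$ and all $I,I'$ with rational endpoints. The substitution $u=Xe^x$ gives
$$
B_c(f_I,f_{I'})=\int\chi\Big(\log\frac uX\Big)P_I(u)P_{I'}(u+u^c)\,\frac{du}u .
$$
Take $I=[0,\theta]$ with $\theta$ small. If $u\in p+I$, then $u+u^c$ exceeds $p+p^c$ by at most $2\theta$. Hence
$$
u+u^c-q\in[2\theta,1)\ \Longrightarrow\ q=p+[p^c]\ \Longrightarrow\ u+u^c-q\in[0,1+2\theta).
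$$
Use \eqref{twinlow} with $I'=[2\theta,1)$, let $\chi$ approach an indicator function from below, and let $\theta\to0$. For fixed $0<\alpha<\beta$ we get
\begin{equation}\label{window}
\sum_{\substack{\alpha X<p\le\beta X\\ p+[p^c]\text{ prime}}}\frac{(\log p)^2}p\ge\log\frac\beta\alpha+o(1)\qquad(\nu=2^l,\ l\to\infty).
\end{equation}
Cut $(\alpha X,X]$ into many short ranges and let $\alpha\to0$. This gives \eqref{limsup}.

If $J\subset(2/15,1)$, we use \eqref{twinlim} with both choices of $I'$. Then \eqref{window} holds with equality as $\nu\to\infty$ through all integers. It follows that
$$
\pi_c(\beta X)-\pi_c(X)=(\beta-1+o(1))X(\log X)^{-2},
$$
uniformly for $1\le\beta\le2$ by monotonicity. Summing over dyadic ranges gives the asymptotic formula. \qed

\section{Proof of Theorems \ref{shell} and \ref{floor}}

\subsection{Prime pairs in thin shells}
We may assume that $s\le1$. Put $\eta=\kappa/20$, $I=[0,X^{-2\eta}]$ and $m=[\nu/4]$. For any $s$-measure $\mu$, Lemma \ref{primes}(a) and Theorem \ref{smooth}(ii) give
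$$
\int\sup_{|t|\le2}\big|G_{c,t}(f_I,f_I)-G_{c,t}(\Phi_m,\Phi_m)\big|\,d\mu(c)\ll\nu^2X^{4\eta-\kappa/4}=\nu^2X^{-\eta}.
$$
This is summable over $\nu$. By Lemma \ref{primes}(c), it follows that $\mu$-almost every $c$ satisfies
\begin{equation}\label{Glim}
\sup_{|t|\le2}\Big|G_{c,t}(f_I,f_I)-\int\chi\Big|\to0\qquad\text{for all }\chi\in\mathcal X.
\end{equation}
So the set $E_s$ on which \eqref{Glim} fails has dimension at most $s$.

Let $c\notin E_s$ and $X\le R<2X$. The map $(t,\tau)\mapsto(x,y)$ preserves area. Integrating \eqref{Glim} over $t$, we find for $R-2\le R_1<R_2\le R+2$ that
$$
\iint\limits_{R_1<(u_1^c+u_2^c)^{1/c}\le R_2}\chi\Big(\log\frac{u_1}{u_2}\Big)P_I(u_1)P_I(u_2)\,\frac{du_1du_2}{u_1u_2}=\Big(\int\chi+o(1)\Big)\frac{R_2-R_1}R .
$$
On the support of the integrand, $(u_1,u_2)$ is within $O(X^{-2\eta})$ of a pair of primes $(p,q)$, and $u_1,u_2\asymp X$. Hence $(u_1^c+u_2^c)^{1/c}$ and $(p^c+q^c)^{1/c}$ differ by $O(X^{-2\eta})=o(\Delta)$. We take for $(R_1,R_2]$ the interval $(R,R+\Delta]$, enlarged or shrunk by this amount. We also approximate an indicator function from both sides by members of $\mathcal X$. This gives
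$$
\sum_{\substack{R<(p^c+q^c)^{1/c}\le R+\Delta\\ A\le p/q\le B}}\frac{\log p\,\log q}{pq}\sim\frac\Delta R\log\frac BA
$$
for all fixed $0<A<B$. In this sum, $pq\sim R^2u(1+u^c)^{-2/c}$ with $u=p/q$. Cutting $[A,B]$ into short intervals, we obtain \eqref{asymp}. The last assertion of Theorem \ref{shell} follows on taking $R$ integral and $\Delta=1/2$, since $\bigcap_sE_s$ has dimension zero. \qed

\subsection{Passage to integer parts}
Put $c_0=1+\min(\eta,1/10)$ and let $c\in(1,c_0)\setminus E_s$. For a large integer $N$ write $R=(N+1)^{1/c}$ and $\delta=(\log N)^{-3}$. Apply Theorem \ref{shell} with $\Delta\asymp\delta R^{1-c}$. It provides $\gg\delta R^{2-c}(\log N)^{-2}$ pairs of primes with
$$
N+1-\delta<p^c+q^c\le N+1-\delta/2,\qquad 1/2\le p/q\le2 .
$$
Such a pair satisfies $[p^c]+[q^c]=N$ unless the fractional part of $p^c$ exceeds $1-\delta$. It therefore suffices to show that this happens for only $O(\delta^2R^{2-c})$ pairs.

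Let $g(u)=(N+1-u^c)^{1/c}$. For each of these pairs, $p$ lies in $[R/4,9R/10]$ and determines $q$. Moreover $p^c$ is within $\delta$ of an integer, and $g(p)$ is within $O(\delta R^{1-c})$ of an integer. Majorising these two conditions by Fej\'er kernels, we bound the number of pairs by
\begin{equation}\label{fejer}
\ll\delta^2R^{2-c}+\max_{h_1,h_2}\Big|\sum_{R/4\le m\le9R/10}e^{2\pi i\Theta(m)}\Big|,\qquad\Theta(u)=h_1u^c+h_2g(u).
\end{equation}
The maximum is over integers $h_1\ll1/\delta$ and $h_2\ll R^{c-1}/\delta$, not both zero. We have
$$
\Theta''(u)=(c-1)u^{c-2}\Big(ch_1-h_2(N+1)(N+1-u^c)^{1/c-2}\Big).
$$
If $h_2=0$, the last factor has modulus at least $1$. Otherwise it is monotone, with derivative of modulus $\gg R^{-c}$. After removing an interval of length $R^{3/4}$, we thus have
$$
R^{-5/4}\ll|\Theta''(u)|\ll R^{c-2}/\delta .
$$
By van der Corput's second derivative test \cite[Theorem 2.2]{GK}, the sum in \eqref{fejer} is $\ll R^{c-3/8}/\delta+R^{3/4}$. This is $O(\delta^2R^{2-c})$ because $c<11/10$, and Theorem \ref{floor} follows. \qed

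\section{Proof of Theorem \ref{smooth}}

We treat both parts together. In case (i) we may assume that $\sigma$ is small. In case (ii) we put $\sigma=1$. Let $n=2\lceil3/s\rceil$, so that $ns\ge6$.

\subsection{Reduction to long compositions}
Both bilinear forms can be written as
$$
\int a(x;c,t)f(x)g(\phi(x;c,t))\,dx .
$$
In case (i), $\phi=x+\log(1+\sigma e^{t+(c-1)x})$ and $a=\chi$. In case (ii), $\phi=c^{-1}\log(e^{ct}-e^{cx})$ is an involution of $(-\infty,t)$, and $a=\chi(x-\phi)(1-\partial_x\phi)$, extended by zero. In both cases $a$ is smooth, and $\phi$ is a diffeomorphism in $x$ near the compact support of $a$. We may truncate $f$ and $g$ to a fixed bounded interval.

Let $\mathcal I$ be the integral to be estimated. The forms are continuous in $(c,t)$. So there are Borel functions $t(c)\in[-2,2]$ and $\epsilon(c)=\pm1$ such that $\mathcal I\le2\langle Sg,f\rangle$, where
$$
Sg(x)=\int\epsilon(c)\,a(x;c,t(c))\,g(\phi(x;c,t(c)))\,d\mu(c).
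$$
The operator $S$ is bounded on $L^2(\R)$. Its adjoint has the same shape, with $\phi^{-1}$ in place of $\phi$ and another smooth amplitude. We assume that $g\in\mathcal H(\sigma/\lambda)$. If the hypothesis is on $f$, one exchanges $S$ and $S^*$ in what follows.

By the Cauchy--Schwarz inequality, and H\"older's inequality for the spectral measure of $S^*S$, we have
$$
\mathcal I^n\ll\langle S^*Sg,g\rangle^{n/2}\ll\langle(S^*S)^{n/2}g,g\rangle .
$$
For $\bw=(c_1,\dots,c_n,t_1,\dots,t_n)$ define
$$
x_0=x,\qquad x_i=\phi^{\pm1}(x_{i-1};c_i,t_i),\qquad v(x;\bw)=\frac{x_n-x}\sigma ,
$$
where the signs alternate. Write $\bc=(c_1,\dots,c_n)$ and $\bw(\bc)=(\bc,t(c_1),\dots,t(c_n))$. Expanding the power of $S^*S$ gives
\begin{equation}\label{words}
\mathcal I^n\ll\int\Big|\int A(x;\bw(\bc))\,g(x)\,g\big(x+\sigma v(x;\bw(\bc))\big)\,dx\Big|\,d\mu^n(\bc),
\end{equation}
where $A$ is the product of the $n$ amplitudes. It is bounded and Lipschitz in $x$.

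Let $\mathcal K$ be the compact set of $(x,\bw)$ such that, for each $i$, we have $c_i\in J$ and $|t_i|\le2$, and $(x_{i-1},c_i,t_i)$ lies in the support of the $i$-th amplitude. Every derivative of $v$ is bounded on a neighbourhood of $\mathcal K$ of fixed radius. In case (i) this is uniform in $\sigma$, because $x_n$ is smooth in $(x,\bw,\sigma)$ near $\sigma=0$ and equals $x$ at $\sigma=0$.

\subsection{Application of the Ax--Schanuel theorem}
We need to know that finitely many derivatives of $v$ at one point determine $\bw$ locally. Since the function $t(c)$ is arbitrary, the exceptions have to be described in terms of $\bc$ alone.

\begin{lemma}[Ax]\label{ax}
Let $y_1,\dots,y_m$ be germs of holomorphic functions of one variable which are linearly independent over $\Q$ modulo constants. Then $\C(y_1,\dots,y_m,e^{y_1},\dots,e^{y_m})$ has transcendence degree at least $m+1$ over $\C$.
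\end{lemma}

\begin{proof}
See \cite[Theorem 3]{Ax}.
\end{proof}

\begin{lemma}\label{jets}
In each case there are an integer $k\ge1$ and a non-zero polynomial $Q\in\Z[\bc]$, depending only on $n$, such that
\begin{equation}\label{immersion}
\max_{0\le j\le k}\big|\bu\cdot\nabla_{\bw}\partial_x^jv(x;\bw)\big|\gg|Q(\bc)|\,|\bu|
\end{equation}
for all $\bu\in\R^{2n}$ and $(x,\bw)\in\mathcal K$. In case (i) we assume here that $|Q(\bc)|\ge\sigma^{1/2}$.
\end{lemma}

\begin{proof}
The matrix $(\nabla_{\bw}\partial_x^jv)_{0\le j\le k}$ has bounded entries. By Cramer's rule, it suffices to find a $2n\times2n$ minor of modulus $\gg|Q(\bc)|$.

In case (i), the value of $v$ at $\sigma=0$ is $\sum_i\pm e^{t_i+(c_i-1)x}$. Its derivatives with respect to the parameters are $\pm e^{t_i+(c_i-1)x}$ and $\pm xe^{t_i+(c_i-1)x}$. Their Wronskian is a confluent Vandermonde determinant, of modulus $\asymp Q(\bc)$ with $Q=\prod_{i<j}(c_i-c_j)^4$. For positive $\sigma$ it changes by $O(\sigma)$. This proves the claim with $k=2n-1$.

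In case (ii), put $z_i=e^{c_i(x_{i-1}-x_i)}$. Differentiating $e^{c_ix_{i-1}}+e^{c_ix_i}=e^{c_it_i}$ gives
$$
dx_i=-z_i\,dx_{i-1}+(1+z_i)\,dt_i+c_i^{-1}\big((1+z_i)t_i-z_ix_{i-1}-x_i\big)\,dc_i .
$$
Hence
\begin{equation}\label{partials}
\frac{\partial v}{\partial t_i}=(-1)^{n-i}U_i,\qquad\frac{\partial v}{\partial c_i}=(-1)^{n-i}\,\frac{t_iU_i-V_i}{c_i},
\end{equation}
where
$$
U_i=(1+z_i)z_{i+1}\cdots z_n,\qquad V_i=(z_ix_{i-1}+x_i)z_{i+1}\cdots z_n .
$$
Differentiation with respect to $x$, which we denote by $\partial$, acts by
\begin{equation}\label{ode}
\partial x_i=w_i,\qquad\partial z_i=c_iz_i(1+z_i)w_{i-1},\qquad\text{where }w_i=(-1)^iz_1\cdots z_i .
\end{equation}
We now regard $\partial$ as a derivation of the polynomial ring $\mathcal R=\Z[\bc,x_0,\dots,x_n,z_1,\dots,z_n]$, with $\partial c_i=0$. Let $W\in\mathcal R$ be the Wronskian of the $2n$ polynomials $U_i,V_i$, and let $Z=\prod_iz_i(1+z_i)$. We claim that
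\begin{equation}\label{null}
Q(\bc)Z^e=\sum_{j=0}^lB_j\,\partial^jW
\end{equation}
for some integers $e,l\ge0$, some $B_j\in\mathcal R$ and some non-zero $Q\in\Z[\bc]$.

Suppose not. Embed $\Q(\bc)$ in $\C$ by taking $c_1,\dots,c_n$ algebraically independent. By the Nullstellensatz over $\Q(\bc)$, there is a point of $\C^{2n+1}$ at which every $\partial^jW$ vanishes and $Z$ does not. Consider the holomorphic solution of \eqref{ode} through this point. Along it $W$ vanishes identically, so the germs $U_i,V_i$ are linearly dependent over $\C$.

As polynomials, however, the $U_i,V_i$ are linearly independent. Indeed, the coefficients of $x_0,x_1,\dots$ in a linear relation eliminate $V_1,V_2,\dots$ in turn, and the $U_i$ have distinct degrees. We therefore reach a contradiction once we show that the germs $x_0,\dots,x_n,z_1,\dots,z_n$ are algebraically independent over $\C$.

By comparing logarithmic derivatives, we see from \eqref{ode} that $e^{c_ix_{i-1}}$ is a constant multiple of $z_i/(1+z_i)$. Likewise $e^{c_ix_i}$ is a constant multiple of $1/(1+z_i)$. Let $1\le m\le n$, and assume inductively that $z_1,\dots,z_{m-1}$ are algebraically independent. Then $w_0,\dots,w_{m-1}$ are linearly independent over $\C$, and so $x_0,\dots,x_{m-1}$ are linearly independent over $\C$ modulo constants. Since each $c_i/c_{i+1}$ is irrational, the $2m-1$ germs
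$$
c_ix_{i-1}\quad(1\le i\le m),\qquad c_ix_i\quad(1\le i\le m-1)
$$
are linearly independent over $\Q$ modulo constants. They and their exponentials lie in $\C(x_0,\dots,x_{m-1},z_1,\dots,z_m)$. By Lemma \ref{ax}, the $2m$ generators of this field are algebraically independent, which completes the induction. Repeating the argument with $c_nx_n$ added to the list shows that all $2n+1$ germs are algebraically independent. This proves \eqref{null}.

On $\mathcal K$ we have $Z\gg1$ and $B_j\ll1$. So at each point of $\mathcal K$ there is $j\le l$ with $|\partial^jW|\gg|Q(\bc)|$. Each $\partial^jW$ is a fixed integral combination of $2n\times2n$ minors formed from the derivatives of the $U_i,V_i$ of order at most $k=l+2n-1$. By \eqref{partials}, these minors agree with those of $(\nabla_{\bw}\partial_x^jv)$ up to the factor $\pm c_1\cdots c_n$. The lemma follows.
\end{proof}

\subsection{Application of decoupling}

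\begin{lemma}[Bourgain--Demeter--Guth]\label{bdg}
Let $j\ge1$ and $\ell_j=j(j+1)$, and let $K$ be a power of $2$. For $1\le i\le K$, let $G_i\in L^{\ell_j}(\R^j)$ have Fourier support within distance $CK^{-j}$ of the arc $\{(\tau,\dots,\tau^j):(i-1)/K\le\tau\le i/K\}$. Then, for every $\varepsilon>0$,
$$
\Big\|\sum_iG_i\Big\|_{\ell_j}\ll_{j,C,\varepsilon}K^\varepsilon\Big(\sum_i\|G_i\|_{\ell_j}^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
The result is due to \cite{BDG}. For this formulation see \cite[\S3]{GLYZ}.
\end{proof}

Say that a Borel function $F(u,y)$ has \emph{frequency} $\Lambda$ if $|F|\le1$ and each $F(u,\cdot)$ is continuous with Fourier support in $\Lambda\le|\xi|\le4\Lambda$. Then $\partial_yF\ll\Lambda$ by Bernstein's inequality.

The next lemma is a weak form of local smoothing for polynomial curves; compare Chen, Guo and Yang \cite{CGY}. Its proof uses the iteration of Pramanik and Seeger \cite{PrS}. What matters for us is that the power of $\Lambda$ does not grow with the degree.

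\begin{lemma}\label{poly}
Let $D\ge1$ be an integer, let $B,\Lambda\ge1$ and $0<\delta\le1$, and let $F$ have frequency $\Lambda$. Put
$$
H(\ba)=\int_0^1F(u,a_0+a_1u+\dots+a_Du^D)\,du .
$$
Then $\{\ba\in[-B,B]^{D+1}:|H(\ba)|\ge\delta\}$ can be covered by $O_{B,D}(\Lambda^2\delta^{-(D+1)^2})$ balls of radius $1/\Lambda$.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\psi$ on $\R^{D+1}$ with Fourier support in the unit ball, such that $|\psi|\le1$ everywhere and $|\psi|\ge1/2$ on $[-B-1,B+1]^{D+1}$. We shall prove that
\begin{equation}\label{moment}
\int|\psi H|^{\ell_D}\ll\Lambda^{1-D}.
\end{equation}
To see that this suffices, take a maximal $1/\Lambda$-separated subset of the set to be covered. Since $\nabla H\ll\Lambda$, its points are the centres of disjoint balls of radius $\gg\delta/\Lambda$ on which $|H|\ge\delta/2$. By \eqref{moment}, their number is
$$
\ll\Lambda^{1-D}\delta^{-\ell_D}(\Lambda/\delta)^{D+1}=\Lambda^2\delta^{-(D+1)^2}.
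$$

Let $K$ be a large power of $2$, depending only on $D$. A smooth partition of unity in $\xi$ splits $F$ into $O(1)$ bounded pieces. After conjugating if necessary and changing $\Lambda$ by a bounded factor, we may therefore assume that the Fourier support of each $F(u,\cdot)$ lies in $\Xi=[\Lambda,(1+K^{-D})\Lambda]$.

For $I=[u_0,u_0+r]\subset[0,1]$, let $H_I(\ba)$ be the mean over $I$ of the integrand defining $H$. The Fourier support of $\psi H_I$ lies within distance $1$ of
$$
\{\xi(1,u,\dots,u^D):\xi\in\Xi,\ u\in I\}.
$$
Let $1\le j\le D$, and consider the surjective linear map $\mathcal L:\R^{D+1}\to\R^j$ given by
$$
\mathcal L(\zeta)_i=\Lambda^{-1}r^{-i}\sum_{l=0}^i\binom il(-u_0)^{i-l}\zeta_l\qquad(1\le i\le j).
$$
It has norm $O(\Lambda^{-1}r^{-j})$. For $u=u_0+r\tau$, it sends $\xi(1,u,\dots,u^D)$ to $(\xi/\Lambda)(\tau,\dots,\tau^j)$.

Assume that $(r/K)^j\ge1/\Lambda$. Split $I$ into $K$ equal intervals $I'$, so that $H_I=K^{-1}\sum H_{I'}$. For each $\ba$, the functions $\mathbf y\mapsto(\psi H_{I'})(\ba+\mathcal L^T\mathbf y)$ on $\R^j$ satisfy the hypothesis of Lemma \ref{bdg} with $C=O_D(1)$. Apply that lemma and H\"older's inequality, and integrate over $\ba\in\ker\mathcal L$. For $K$ large enough, this gives
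\begin{equation}\label{step}
\int|\psi H_I|^{\ell_j}\le K^{1-\ell_j/2}\max_{I'}\int|\psi H_{I'}|^{\ell_j}.
\end{equation}

Let $M=[\log\Lambda/\log K]$. For $m=1,\dots,M$ in turn, apply \eqref{step} with $r=K^{1-m}$ and $j=j_m=\min(D,[M/m])$. The $j_m$ are non-increasing. Since $|\psi H_I|\le1$, lowering the exponent between two steps can only increase the integral. The last integral is at most $\int|\psi|^2\ll1$. Finally,
$$
\sum_{m=1}^M\frac{j_m(j_m+1)}2=\sum_{j=1}^Dj\Big[\frac Mj\Big]\ge DM-D^2 .
$$
Hence $\int|\psi H|^{\ell_D}\ll K^{M-DM}\ll\Lambda^{1-D}$, which is \eqref{moment}.
\end{proof}

\subsection{Completion of the proof}
Let $k$ and $Q$ be as in Lemma \ref{jets}. There is $\beta\in(0,1]$, depending only on $s$ and $Q$, such that
\begin{equation}\label{sublevel}
\mu^n\{\bc:|Q(\bc)|\le\delta\}\ll\delta^\beta\qquad(0<\delta\le1).
\end{equation}
This follows by induction on the number of variables. Suppose that $Q$ has degree $d\ge1$ in its last variable, with leading coefficient $Q_0$. If $|Q|\le\delta$, then either $|Q_0|\le\delta^{1/2}$, or the last variable is within $\delta^{1/(2d)}$ of one of $d$ roots.

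In case (i), let $\mathcal C$ be the set of $\bc\in J^n$ with $|Q(\bc)|\ge\sigma^{1/2}$. In case (ii), let $\mathcal C=J^n$. We claim that there is $\kappa_1=\kappa_1(s)>0$ such that
\begin{equation}\label{band}
\int_{\mathcal C}\Big|\int A(x;\bw(\bc))\,F\big(x,v(x;\bw(\bc))\big)\,dx\Big|\,d\mu^n(\bc)\ll\Lambda^{-\kappa_1}
\end{equation}
whenever $F$ has frequency $\Lambda\ge1$. We may assume that $\Lambda$ is large. Put
$$
D=2k,\qquad r=\Lambda^{-1/D},\qquad\delta=\Lambda^{-1/((D+1)^2+3n+1)}.
$$
Split the range of $x$ into $O(1/r)$ intervals, and consider one of them, $[x_*,x_*+r]$. If $(x_*,\bw(\bc))\notin\mathcal K$, then $A$ vanishes at $x_*$, and the interval contributes $O(r^2)$ to the inner integral. Otherwise we replace $A$ by its value at $x_*$, and $v$ by its Taylor polynomial of degree $D$. Since $\Lambda r^{D+1}=r$, the contribution is then
\begin{equation}\label{piece}
\ll r\,|H(\ba(\bc))|+r^2,\qquad\text{where }a_j(\bc)=\frac{r^j}{j!}\,\partial_x^jv(x_*;\bw(\bc))\ll1 .
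\end{equation}
Here $H$ is the function of Lemma \ref{poly} formed with $F(x_*+ru,y)$. It does not depend on $\bc$.

Fix a ball of radius $1/\Lambda$ in $\R^{D+1}$. We estimate the measure of the set of $\bc\in\mathcal C$ such that $(x_*,\bw(\bc))\in\mathcal K$, $|Q(\bc)|\ge\delta$, and $\ba(\bc)$ lies in this ball. Divide the range of $\bw$ into $O(\delta^{-2n})$ cubes whose side is a small constant times $\delta$. Suppose that two such $\bc$ give points $\bw,\bw'$ in the same cube. By \eqref{immersion} and Taylor's theorem,
$$
\delta\,|\bw-\bw'|\ll\max_{j\le k}\big|\partial_x^jv(x_*;\bw)-\partial_x^jv(x_*;\bw')\big|\ll\Lambda^{-1}r^{-k}=\Lambda^{-1/2}.
$$
Each cube therefore accounts for $\mu^n$-measure $\ll(\Lambda^{-1/2}/\delta)^{ns}\le\Lambda^{-3}\delta^{-n}$. So the ball accounts for measure $O(\Lambda^{-3}\delta^{-3n})$.

By Lemma \ref{poly} and \eqref{sublevel}, the set of $\bc$ in \eqref{piece} with $|H(\ba(\bc))|\ge\delta$ has measure
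$$
\ll\delta^\beta+\Lambda^2\delta^{-(D+1)^2}\cdot\Lambda^{-3}\delta^{-3n}=\delta^\beta+\delta .
$$
Since $|H|\le1$, summing \eqref{piece} over the intervals bounds the left side of \eqref{band} by $O(\delta^\beta+r)$. This proves the claim.

It remains to decompose $g$. Let $\rho$ be a Schwartz function whose Fourier transform is $1$ on $[-1,1]$ and is supported in $[-2,2]$. Write $\rho_N(x)=N\rho(Nx)$ and $\Lambda_i=2^i\lambda^{1/2}$. Then, with convergence in $L^2$,
$$
g=g*\rho_{\Lambda_0/\sigma}+\sum_{i\ge0}g_i,\qquad g_i=g*(\rho_{2\Lambda_i/\sigma}-\rho_{\Lambda_i/\sigma}).
$$
As $g\in\mathcal H(\sigma/\lambda)$, integration by parts shows that the first term is $O(\lambda^{-1/2})$ everywhere. Each function $g(x)g_i(x+\sigma y)$ is a bounded multiple of a function of frequency $\Lambda_i$.

In \eqref{words}, the complement of $\mathcal C$ contributes $O(\sigma^{\beta/2})$ in case (i), by \eqref{sublevel}, and nothing in case (ii). On $\mathcal C$ we insert the decomposition into the second factor $g$ and apply \eqref{band} to each $g_i$. We conclude that
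$$
\mathcal I^n\ll\lambda^{-1/2}+\sum_{i\ge0}\Lambda_i^{-\kappa_1}+\sigma^{\beta/2},
$$
where the last term is present only in case (i). Theorem \ref{smooth} follows, with $\kappa$ the smaller of the values of $\min(\kappa_1,\beta)/(2n)$ in the two cases. \qed

\section{Remarks and open questions}

\begin{enumerate}
\item The proofs give no explicit admissible exponent. We expect that Theorem \ref{twin} has no exceptions, and that \eqref{goldbach} is soluble in primes for all large $N$ whenever $1<c<2$. In Theorem \ref{shell}, the exponent $c=1$ is a true exception, for reasons of parity.

\item We have not computed $\eta$ or $c_0$, and our $c_0$ tends to $1$ as $s\to0$. It would be interesting to obtain dimension zero in Theorem \ref{floor} on a fixed interval of exponents.

\item The number $2/15$ enters only through Lemma \ref{primes}(d). Any improvement of the prime number theorem in almost all short intervals lowers it accordingly.

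\item The method does not apply to primes of the form $[\alpha p]$. The maps $u\mapsto\alpha u$ form a group, so composing them produces no new curves, and Lemma \ref{jets} fails. We do not know whether the exceptional set of $\alpha$ in that problem has dimension zero.
\end{enumerate}

\end{document}
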